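\documentclass[letterpaper, DIV=17]{scrartcl}
\usepackage{amsmath,amssymb,amsthm,mathtools,bm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\bsig}{\boldsymbol{\sigma}}
\newcommand{\btau}{\boldsymbol{\tau}}
\newcommand{\brho}{\boldsymbol{\rho}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\tmix}{t_{\mathrm{mix}}}

\begin{document}
\title{Freezing and slow mixing of the Ising perceptron at every temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the strong freezing conjecture for the asymmetric Ising perceptron: at every margin and every constraint density, all but an $e^{-c\sqrt N}$ fraction of the solutions lie at linear distance from all other solutions. Typical configurations remain isolated at every positive temperature, and Glauber dynamics is exponentially slow however high the temperature is. The proof combines a Gaussian decomposition on Hamming spheres, a union bound weighted by the Gibbs measure, and a bottleneck bound.
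\end{abstract}

\section{Introduction}
\subsection{Main result}

The Ising perceptron with constraint density $\alpha>0$ and margin $\kappa\in\mathbb R$ is built from $M=\lfloor\alpha N\rfloor$ independent standard Gaussian vectors $g_1,\dots,g_M\in\mathbb R^N$, called patterns. The energy of $\bsig\in\{-1,1\}^N$ is the number of constraints that it violates:
\begin{equation}\label{eq:H}
H(\bsig)\coloneqq\sum_{j=1}^M v_{g_j}(\bsig),\qquad
v_g(\bsig)\coloneqq\one\big[\langle g,\bsig\rangle<\kappa\sqrt N\,\big].
\end{equation}
The set of solutions is $\cS\coloneqq\{\bsig\mid H(\bsig)=0\}$. At inverse temperature $\beta\in(0,\infty)$ the Gibbs distribution is
\begin{equation}
\pi(\bsig)\coloneqq Z^{-1}e^{-\beta H(\bsig)},\qquad Z\coloneqq\sum_{\bsig}e^{-\beta H(\bsig)} .
\end{equation}
For $\beta=\infty$ we let $\pi$ be the uniform distribution on $\cS$, with $\pi\equiv0$ if $\cS$ is empty.

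Write $d$ for the Hamming distance, and $B_k(\bsig)$ and $S_k(\bsig)$ for the closed ball and the sphere of radius $k$ about $\bsig$. We measure the depth of the well around a configuration through the exceptional sets
\begin{equation}\label{eq:D}
\cD_k(a)\coloneqq\Big\{\bsig\ \Big|\ \min_{\btau\in S_k(\bsig)}H(\btau)<H(\bsig)+a\sqrt{kN}\Big\},\qquad a>0 .
\end{equation}
Thus $\bsig\notin\cD_k(a)$ means that every way of flipping $k$ spins costs at least $a\sqrt{kN}$. Throughout, constants and the meaning of ``large $N$'' depend only on $\alpha,\kappa,\beta$.

\begin{theorem}\label{thm:main}
For every $\alpha>0$, $\kappa\in\mathbb R$ and $\beta\in(0,\infty]$ there are $a,c,\delta>0$ such that for large $N$ and all integers $1\le k\le\delta N$:
\begin{equation}\label{eq:main}
\E\big[\pi(\cD_k(a))\big]\le e^{-c\sqrt{kN}} .
\end{equation}
\end{theorem}

The case $\beta=\infty$ of the following corollary is the strong freezing conjecture.

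\begin{cor}\label{cor:frozen}
For every $\alpha>0$, $\kappa\in\mathbb R$ and $\beta\in(0,\infty]$ there are $c,\delta>0$ such that for large $N$, with probability at least $1-e^{-c\sqrt N}$:
\begin{equation}\label{eq:frozen}
\pi\Big(\Big\{\bsig\ \Big|\ \pi\big(B_{\delta N}(\bsig)\setminus\{\bsig\}\big)>e^{-c\sqrt N}\pi(\bsig)\Big\}\Big)\le e^{-c\sqrt N}.
\end{equation}
For $\beta=\infty$ this says that at most $e^{-c\sqrt N}|\cS|$ solutions have another solution within distance $\delta N$.
\end{cor}

For $\beta<\infty$, we call an irreducible, aperiodic Markov chain $(\bsig_t)_{t\ge0}$ a \emph{single-spin chain} if $\pi$ is stationary for it and its transition matrix obeys $P(\bsig,\btau)=0$ for $d(\bsig,\btau)>1$. Glauber dynamics is an example. Its mixing time is
\[
\tmix\coloneqq\min\Big\{t\ \Big|\ \max_{\bsig}\|P^t(\bsig,\cdot)-\pi\|_{\mathrm{TV}}\le\tfrac14\Big\}.
\]

\begin{theorem}\label{thm:dyn}
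For every $\alpha>0$, $\kappa\in\mathbb R$ and $\beta\in(0,\infty)$ there are $c,\delta>0$ such that the following holds for large $N$ and every single-spin chain.
\begin{enumerate}
\item $\PP\big(\tmix\ge e^{cN}\big)\ge1-e^{-cN}$.
\item If $\bsig_0$ is drawn from $\pi$, then for all integers $1\le k\le\delta N$, with probability taken over the patterns and the chain:
\begin{equation}
\PP\Big(d(\bsig_t,\bsig_0)\ge k\ \text{ for some }t\le e^{c\sqrt{kN}}\Big)\le e^{-c\sqrt{kN}} .
\end{equation}
\end{enumerate}
\end{theorem}

In equilibrium the chain therefore flips no spin at all for time $e^{c\sqrt N}$, and it stays in a small ball for a time exponential in $N$. All three statements are proved in Section~\ref{sec:proof}.

\subsection{Discussion}

The model \eqref{eq:H} was studied by Gardner and Derrida \cite{GD88}. Krauth and M\'ezard \cite{KM89} predicted that for $\kappa=0$ solutions exist up to $\alpha\approx0.83$. Their analysis rests on a \emph{frozen} form of one-step replica symmetry breaking, in which the overlap within a pure state equals one. Huang, Wong and Kabashima \cite{HWK13,HK14} sharpened this picture to the prediction that at every positive density a typical solution is separated from all others by a distance of order $N$. This is known as strong freezing. On the dynamical side, Horner \cite{H92} predicted that single-spin dynamics freezes while the entropy is still positive.

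\bigskip\noindent
Rigorous work on \eqref{eq:H} has mostly concerned the number of solutions. Solutions exist at small density \cite{KR98}, where the free energy is replica symmetric \cite{T00,BNSX22}. The Krauth--M\'ezard capacity was established in \cite{DS19,H24}, subject to numerical conditions. We use none of these results. Corollary~\ref{cor:frozen} holds on the whole satisfiable range without locating its endpoint.

\bigskip\noindent
The closest earlier results concern the \emph{symmetric} perceptron, whose constraints are $|\langle g,\bsig\rangle|\le\kappa\sqrt N$. Following Aubin, Perkins and Zdeborov\'a \cite{APZ19}, strong freezing was proved for that model by Perkins and Xu \cite{PX21}, under an analytic assumption, and by Abbe, Li and Sly \cite{ALS21}. Both proofs establish isolation for a planted solution and transfer it to a uniform one, in the spirit of \cite{AC08}. The transfer works because $|\cS|$ is close to its mean.

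For the asymmetric model \eqref{eq:H}, $|\cS|$ is exponentially smaller than its mean already at small $\alpha$. The transfer then loses a factor exponential in $N$, while a planted solution fails to be isolated with probability $e^{-\Theta(\sqrt N)}$. To our knowledge strong freezing has remained a conjecture for this model at every density; see \cite{PX21,GHLS26}. Our proof needs no comparison of $|\cS|$ or $Z$ with its mean. This is also why it applies at all positive temperatures, including densities above the capacity.

\bigskip\noindent
Theorem~\ref{thm:main} does not extend from typical to all solutions. Rare connected clusters were predicted in \cite{BILSZ15}, and at small density efficient algorithms find them \cite{ALS22}. We make no claim about the hardness of finding a solution, nor about the remaining parts of the Krauth--M\'ezard picture, such as the overlap between different states.

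\bigskip\noindent
\textbf{Related models.}
Theorem~\ref{thm:dyn} shows that the Ising perceptron has no temperature range of fast mixing. Gaussian spin glasses behave differently. Glauber dynamics for the Sherrington--Kirkpatrick model mixes rapidly for all $\beta<1$ \cite{OAI1}, and for $\beta>1$ it mixes in subexponential time from a Gibbs-typical start \cite{OAI2}. Sellke \cite{S25} obtained exponentially slow mixing from the worst start at large $\beta$ by using gapped states; see \cite{MW26} for their annealed count. For the $p$-spin glass with large $p$, Kouraich and Warzel \cite{KW26} proved exponentially slow mixing for $\beta>C\ln p/p$. In these models the mean energy cost of flipping $rN$ spins is of order $rN$, which beats the entropy $Nr\ln(1/r)$ only if $\beta$ is large enough. In the perceptron the cost is of order $\sqrt r\,N$, which wins at every $\beta$ once $r$ is small.

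\section{Proof}\label{sec:proof}

We follow the scheme of Kouraich and Warzel \cite{KW26}, which was itself prompted by \cite{S25}. The Gaussian field on a Hamming sphere is split into a part determined by the center and an independent remainder. A union bound over the sphere produces a well, and two disjoint wells produce a bottleneck.

In \cite{KW26} the union bound also runs over all centers of low energy. That cannot work here, because some solutions are not isolated. We weight each center by $\pi(\bsig)$ instead, and control the random normalization of $\pi$ by monotonicity: a constraint that $\bsig$ satisfies can only increase $\pi(\bsig)$. At zero temperature this is enough. At positive temperature it has to be made strict, which is the main work. The auxiliary tools are standard: Poissonization, the one-variable case of Harris's inequality \cite{H60}, and the removal of one constraint as in Talagrand's cavity method \cite{T00}.

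\subsection{Deterministic bottleneck bound}

The size of a sphere is bounded by the binary entropy:
\begin{equation}\label{eq:binom}
|S_k(\bsig)|=\binom Nk\le e^{N\gamma(k/N)},\qquad\gamma(r)\coloneqq-r\ln r-(1-r)\ln(1-r).
\end{equation}
Note that $\gamma(r)/\sqrt r\to0$ as $r\downarrow0$. We use the bottleneck bound \cite[Theorem 7.4]{LP17}: every nonempty set $B$ with $\pi(B)\le\frac12$ satisfies
\begin{equation}\label{eq:bottleneck}
\frac1{4\,\tmix}\le\frac1{\pi(B)}\sum_{\bsig\in B,\ \btau\notin B}\pi(\bsig)P(\bsig,\btau).
\end{equation}

\begin{lemma}\label{lem:det}
Let $\beta<\infty$ and $a>0$, and let $\delta\in(0,\frac12)$ be so small that $\gamma(r)\le\beta a\sqrt r/2$ on $(0,\delta]$. Let $1\le k\le\delta N$ and $\bsig\notin\cD_k(a)$. Then:
\begin{enumerate}
\item $\pi(S_k(\bsig))\le e^{-\beta a\sqrt{kN}/2}\,\pi(\bsig)$.
\item A single-spin chain started at $\bsig$ reaches distance $k$ within $T$ steps with probability at most $Te^{-\beta a\sqrt{kN}/2}$.
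\item If there is also $\bsig'\notin\cD_k(a)$ with $d(\bsig,\bsig')>2k$, then $4\,\tmix\ge e^{\beta a\sqrt{kN}/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first claim follows from \eqref{eq:D} and \eqref{eq:binom}.

Stationarity gives $\pi(\bsig)P^t(\bsig,\btau)\le\pi(\btau)$. So at each time the chain lies on $S_k(\bsig)$ with probability at most $\pi(S_k(\bsig))/\pi(\bsig)$. It cannot jump over this sphere, which proves the second claim.

In the third claim the balls $B_k(\bsig)$ and $B_k(\bsig')$ are disjoint, so one of them, say $B_k(\bsig)$, has mass at most $\frac12$. It can only be left from $S_k(\bsig)$. Hence the right side of \eqref{eq:bottleneck} is at most $\pi(S_k(\bsig))/\pi(\bsig)$.
\end{proof}

\subsection{Probabilistic bounds}

Let $d(\bsig,\btau)=k=rN$, and let $g$ be a standard Gaussian vector, with probability and expectation denoted by $\PP_g$ and $\E_g$. The Gaussian decomposition of the field at $\btau$ reads
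\begin{equation}\label{eq:Gdec}
\frac{\langle g,\btau\rangle}{\sqrt N}=(1-2r)\,\frac{\langle g,\bsig\rangle}{\sqrt N}+2\sqrt{r(1-r)}\;G,
\end{equation}
where $G$ is standard normal and independent of $\langle g,\bsig\rangle$. The remainder has size $\sqrt r$, so a fraction of order $\sqrt r$ of all patterns separates the two configurations. To make this precise, set
\begin{equation}
D_+\coloneqq\{g\mid v_g(\bsig)=0,\ v_g(\btau)=1\},\qquad D_-\coloneqq\{g\mid v_g(\bsig)=1,\ v_g(\btau)=0\}.
\end{equation}

\begin{lemma}\label{lem:split}
For all $r\in[0,1]$ we have $\PP_g(D_+)=\PP_g(D_-)=\Delta(r)$, where
\begin{equation}\label{eq:Delta}
\Delta(r)\coloneqq\int_0^r\exp\Big(-\frac{\kappa^2}{2(1-x)}\Big)\frac{dx}{2\pi\sqrt{x(1-x)}} .
\end{equation}
Moreover, $\Delta(r)\le\sqrt r/2$ on $[0,1]$, and $\Delta(r)\ge c_\kappa\sqrt r$ on $[0,\frac12]$ with $c_\kappa\coloneqq e^{-\kappa^2}/4$.
\end{lemma}

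\begin{proof}
By \eqref{eq:Gdec}, the two normalized fields are standard normal variables $X,Y$ with correlation $q=1-2r$, and
\[
\PP_g(D_\pm)=\PP(X\ge\kappa)-\PP(X\ge\kappa,\,Y\ge\kappa).
\]
This vanishes at $r=0$. By Plackett's identity \cite{P54}, the $q$-derivative of the last probability is the joint density at $(\kappa,\kappa)$, which equals $e^{-\kappa^2/(1+q)}/(2\pi\sqrt{1-q^2})$. This gives \eqref{eq:Delta}. Dropping the exponential yields $\Delta(r)\le\pi^{-1}\arcsin\sqrt r\le\sqrt r/2$. For $x\le\frac12$ the integrand is at least $e^{-\kappa^2}/(2\pi\sqrt x)$, which yields the lower bound.
\end{proof}

The quantity that enters the weighted union bound is
\begin{equation}\label{eq:A}
A_k(t)\coloneqq2^N\,\E\Big[\pi(\bsig)\,e^{-t(H(\btau)-H(\bsig))}\Big],\qquad t\ge0 .
\end{equation}
The law of the patterns is invariant under permutations and sign changes of the coordinates. Hence $A_k(t)$ depends on $\bsig,\btau$ only through $k$. For the same reason $\E[\pi(\bsig)]$ does not depend on $\bsig$, so it is at most $2^{-N}$, with equality if $\beta<\infty$.

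We first bound \eqref{eq:A} at zero temperature.

\begin{prop}\label{prop:zero}
Let $\beta=\infty$ and $M\ge1$. For all $t\ge0$ and $1\le k\le N$:
\begin{equation}\label{eq:zero}
A_k(t)\le e\sqrt M\,\exp\big(-(1-e^{-t})\,M\Delta(k/N)\big).
\end{equation}
\end{prop}

\begin{proof}
Replace the number of patterns by a Poisson variable of mean $M$, and write $\widehat\E$ for the new expectation. The number $n$ of patterns in $D_+$ is Poisson with mean $M\Delta(r)$. Given $n$, these patterns are independent and identically distributed. The patterns outside $D_+$ are independent of all of this.

Adding a pattern from $D_+$ does not affect whether $\bsig$ is a solution, and it can only shrink $\cS$. It therefore cannot decrease $\pi(\bsig)$. Hence $h(n)\coloneqq\widehat\E[\pi(\bsig)\mid n]$ is nondecreasing in $n$.

Whenever $\pi(\bsig)>0$, we have $H(\bsig)=0$ and $H(\btau)=n$. A nondecreasing and a nonincreasing function of one random variable are negatively correlated, so
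\[
\widehat\E\Big[\pi(\bsig)e^{-t(H(\btau)-H(\bsig))}\Big]
=\widehat\E\big[h(n)e^{-tn}\big]
\le\widehat\E[\pi(\bsig)]\ \widehat\E\big[e^{-tn}\big]
\le2^{-N}e^{-(1-e^{-t})M\Delta(r)} .
\]
By Stirling's formula, the number of patterns equals $M$ with probability at least $1/(e\sqrt M)$. Since the integrand is nonnegative, restricting to that event proves \eqref{eq:zero}.
\end{proof}

For the rest of this subsection let $\beta<\infty$, and put
\[
b\coloneqq1-e^{-\beta},\qquad u\coloneqq\E_g[v_g(\bsig)].
\]
Monotonicity now only shows that $D_+$ receives at least as many patterns as $D_-$ on average. A strict excess comes from competing configurations far from $\bsig$. We find these in two steps. The first shows that the Gibbs energy lies below its infinite-temperature value $uM$.

We use McDiarmid's inequality \cite{McD89}. If replacing one pattern changes a function $F$ of the patterns by at most $L$, then
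\begin{equation}\label{eq:McD}
\PP(|F-\E F|\ge x)\le2\exp\big(-2x^2/(ML^2)\big).
\end{equation}

\begin{lemma}\label{lem:energy}
There are $\eta,c_0>0$ and $\eps_0\in(0,\frac14)$ such that for large $N$:
\begin{equation}\label{eq:energy}
\E\big[\pi\big(H>(u-\eta)M\big)\big]\le e^{-c_0N},
\end{equation}
and, if $\kappa=0$,
\begin{equation}\label{eq:antipodal}
\E\big[\pi^{\otimes2}\big(d(\bsig,\brho)>(1-\eps_0)N\big)\big]\le3e^{-c_0N}.
\end{equation}
\end{lemma}

\begin{proof}
Let $Z_j$ and $\pi_j$ be the partition function and the Gibbs distribution built from the first $j$ patterns. Then $Z_0=2^N$ and $Z_{j+1}/Z_j=1-bV_j$, where $V_j\coloneqq\pi_j(v_{g_{j+1}}=1)$.

The function $V\mapsto\ln(1-bV)+\beta V$ vanishes at $0$ and $1$, and its second derivative is at most $-b^2$. It is thus at least $b^2V(1-V)/2$ on $[0,1]$. Averaging over $g_{j+1}$ with Lemma~\ref{lem:split} gives
\[
\E\ln\frac{Z_{j+1}}{Z_j}\ge-\beta u+\frac{b^2}2\,\E\sum_{\bsig,\brho}\pi_j(\bsig)\pi_j(\brho)\,\Delta\Big(\frac{d(\bsig,\brho)}N\Big).
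\]
We have $\pi_j\le e^{\beta j}2^{-N}$ pointwise, and a ball of radius $N/4$ has at most $2^Ne^{-N/8}$ points. So for $j\le N/(16\beta)$ each such ball has $\pi_j$-mass at most $e^{-N/16}\le\frac12$, and the double sum is at least $\Delta(\frac14)/2$. Summing over $j<M$, we find $c_1>0$ with
\[
\E\ln Z\ge N\ln2-\beta uM+2c_1N .
\]
By \eqref{eq:McD} with $L=\beta$, we have $\ln Z\ge N\ln2-\beta uM+c_1N$ outside an event of exponentially small probability. In that case $\pi(H>(u-\eta)M)\le e^{\beta\eta M-c_1N}$. The choice $\eta=c_1/(2\alpha\beta)$ proves \eqref{eq:energy}.

Now let $\kappa=0$, so that $u=\frac12$. Two configurations of energy at most $(\frac12-\eta)M$ satisfy at least $2\eta M$ common constraints. A fixed pair at distance $sN>(1-\eps_0)N$ satisfies a given constraint jointly with probability $\frac12-\Delta(s)=\Delta(1-s)\le\sqrt{\eps_0}$. Hence the probability that some pair at such a distance satisfies $2\eta M$ common constraints is at most $4^N2^M\eps_0^{\eta M}$. For small $\eps_0$ this is at most $e^{-c_0N}$. Together with \eqref{eq:energy} for each of the two replicas, this proves \eqref{eq:antipodal}.
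\end{proof}

Fix $\bsig,\btau$ at distance $k=rN\geq 0$ and $\lambda\in[0,\frac12]$. We tilt the law of the patterns by the integrand of $A_k(\lambda\beta)$:
\begin{equation}\label{eq:Q}
\frac{d\Q}{d\PP}\coloneqq\frac{2^N\pi(\bsig)^{1-\lambda}\pi(\btau)^{\lambda}}{A_k(\lambda\beta)} .
\end{equation}
The patterns are exchangeable under $\Q$. Let $\pi'\coloneqq\pi_{M-1}$ be the Gibbs distribution without the last pattern, and set
\[
V(g)\coloneqq\pi'(v_g=1),\qquad W(g)\coloneqq\sum_{\brho}\pi'(\brho)e^{-\beta v_g(\brho)}=1-bV(g)\in[e^{-\beta},1].
\]
Then $\pi(\brho)=\pi'(\brho)e^{-\beta v_{g_M}(\brho)}/W(g_M)$, and in particular $\pi'\le e^\beta\pi$. Under $\Q$, conditionally on $g_1,\dots,g_{M-1}$, the last pattern has density $f/\bar f$ with respect to $\PP_g$, where
\begin{equation}\label{eq:f}
f(g)\coloneqq\frac{e^{-\beta[(1-\lambda)v_g(\bsig)+\lambda v_g(\btau)]}}{W(g)},\qquad\bar f\coloneqq\E_g[f].
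\end{equation}
Both $f$ and $\bar f$ take values in $[e^{-\beta},e^\beta]$.

With the constants of Lemma~\ref{lem:energy}, define
\[
m\coloneqq\tfrac12\eta e^{-\beta},\qquad\eps\coloneqq\min\{\eps_0,(m/4)^2\},
\]
and the set of remote configurations
\begin{equation}\label{eq:R}
R\coloneqq\{\brho\mid d(\bsig,\brho)/N\in J\},\qquad
J\coloneqq\begin{cases}[\eps,1]&\text{if }\kappa\ne0,\\ [\eps,1-\eps]&\text{if }\kappa=0.\end{cases}
\end{equation}
The second step shows that $R$ carries a positive share of the Gibbs mass. If it did not, the last pattern would be almost unbiased under $\Q$, and the energy of $\bsig$ would be close to $uM$.

\begin{lemma}\label{lem:remote}
For large $N$, all $\lambda\in[0,\frac12]$ and all $0\le k\le\eps N$ with $A_k(\lambda\beta)\ge e^{-c_0N/4}$:
\begin{equation}
\E_\Q[\pi'(R)]\ge m .
\end{equation}
\end{lemma}

\begin{proof}
For any function $Y$ of the patterns with values in $[0,1]$, H\"older's inequality gives
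\begin{equation}\label{eq:Holder}
\E_\Q[Y]\le\frac{\big(2^N\E[\pi(\bsig)Y]\big)^{1-\lambda}\big(2^N\E[\pi(\btau)Y]\big)^{\lambda}}{A_k(\lambda\beta)}
\le e^{c_0N/4}\big(2^N\E[\pi(\bsig)Y]\big)^{1/2},
\end{equation}
because both brackets are at most one. Take $Y=\one[H(\bsig)>(u-\eta)M]$. By symmetry, $2^N\E[\pi(\bsig)Y]$ is the left side of \eqref{eq:energy}. Using exchangeability we obtain
\begin{equation}\label{eq:lowenergy}
\E_\Q[v_{g_M}(\bsig)]=M^{-1}\E_\Q[H(\bsig)]\le u-\eta+e^{-c_0N/4}.
\end{equation}

On the other hand, comparing the numerator and the denominator of \eqref{eq:f} with $e^{-\beta v_g(\bsig)}$ gives
\[
|f(g)-1|\le e^\beta\Big(\one[v_g(\btau)\ne v_g(\bsig)]+\sum_{\brho}\pi'(\brho)\,\one[v_g(\brho)\ne v_g(\bsig)]\Big).
\]
By Lemma~\ref{lem:split}, two configurations at distance $sN$ disagree on $g$ with probability $2\Delta(s)\le\sqrt s$. Therefore
\[
\E_g|f-1|\le e^\beta\Big(2\sqrt\eps+\pi'\big(d(\bsig,\cdot)\ge\eps N\big)\Big).
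\]
The total variation distance between the conditional law of $g_M$ and $\PP_g$ is
\[
\tfrac12\E_g|f/\bar f-1|\le\tfrac12\big(|1-\bar f|+\E_g|f-1|\big)\le\E_g|f-1| .
\]
It follows that $u-\E_\Q[v_{g_M}(\bsig)]\le\E_\Q\E_g|f-1|$. Combining this with \eqref{eq:lowenergy} yields
\[
\E_\Q\big[\pi'\big(d(\bsig,\cdot)\ge\eps N\big)\big]\ge\eta e^{-\beta}-2\sqrt\eps-e^{-c_0N/4}\ge\tfrac32m-e^{-c_0N/4}.
\]
This proves the claim for $\kappa\ne0$.

For $\kappa=0$, apply \eqref{eq:Holder} to $Y=\pi(d(\bsig,\cdot)>(1-\eps)N)$. By \eqref{eq:antipodal} and $\pi'\le e^\beta\pi$, the expected $\pi'$-mass of these configurations under $\Q$ is at most $\sqrt3\,e^\beta e^{-c_0N/4}$. Subtracting it completes the proof.
\end{proof}

We can now bound \eqref{eq:A} at positive temperature.

\begin{prop}\label{prop:positive}
Let $\beta\in(0,\infty)$. There are $t,c,\delta>0$ such that for large $N$ and all $1\le k\le\delta N$:
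\begin{equation}\label{eq:positive}
A_k(t)\le e^{-c\sqrt{kN}} .
\end{equation}
\end{prop}

\begin{proof}
Fix $\lambda\in(0,\frac12]$ so small that
\begin{equation}\label{eq:lambda}
2e^\beta\sinh(\beta\lambda)\le\tfrac14\,bm\,e^{-2\beta},
\end{equation}
and put $t=\lambda\beta$. Since $\sqrt{kN}\le N$, we may assume $A_k(t)\ge e^{-c_0N/4}$. The function $\ln A_k$ is convex and vanishes at $0$. Hence, with $\Q$ as in \eqref{eq:Q},
\begin{equation}\label{eq:convex}
\ln A_k(t)\le t\,(\ln A_k)'(t)=-t\,\E_\Q[H(\btau)-H(\bsig)]
=-tM\,\E_\Q\Big[\frac{\E_g[f\one_{D_+}]-\E_g[f\one_{D_-}]}{\bar f}\Big].
\end{equation}
We bound the numerator from below. Since $W=1-bV\le1$ and $W-e^{-\beta}=b(1-V)$,
\[
f=\frac{e^{-t}}W\ge e^{-t}(1+bV)\quad\text{on }D_+,\qquad
f=e^{t}\,\frac{e^{-\beta}}W\le e^{t}\big(1-b(1-V)\big)\quad\text{on }D_- .
\]
Both sets have probability $\Delta(r)$. Inserting the definition of $V$ and using $t\le\beta$, we get
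\begin{equation}\label{eq:gain}
\E_g[f\one_{D_+}]-\E_g[f\one_{D_-}]\ge-2\sinh(t)\,\Delta(r)+be^{-\beta}\sum_{\brho}\pi'(\brho)\,T(\brho),
\end{equation}
where
\[
T(\brho)\coloneqq\PP_g\big(v_g(\bsig)\ne v_g(\btau)=v_g(\brho)\big)\ge0 .
\]

For bits $x,y,z$ one has $2\cdot\one[x\ne y=z]=\one[x\ne y]+\one[x\ne z]-\one[y\ne z]$. So by Lemma~\ref{lem:split},
\begin{equation}\label{eq:triple}
T(\brho)=\Delta(r)+\Delta(s)-\Delta(s'),\qquad s\coloneqq\frac{d(\bsig,\brho)}N,\quad s'\coloneqq\frac{d(\btau,\brho)}N .
\end{equation}
Let $\brho\in R$ and $r\le\eps/2$. Since $|s-s'|\le r$, both $s$ and $s'$ lie in $[\eps/2,1]$ if $\kappa\ne0$, and in $[\eps/2,1-\eps/2]$ if $\kappa=0$. On this interval the integrand of \eqref{eq:Delta} is bounded by a constant $L$. For $\kappa\ne0$ this is because the exponential factor removes the singularity at $1$. Set $\delta\coloneqq\min\{\eps/2,(c_\kappa/2L)^2\}$. Then for $r\le\delta$ and $\brho\in R$,
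\[
T(\brho)\ge\Delta(r)-Lr\ge\tfrac12\Delta(r).
\]

Now divide \eqref{eq:gain} by $\bar f\in[e^{-\beta},e^\beta]$ and average over $\Q$. By Lemma~\ref{lem:remote} and \eqref{eq:lambda}, the last expectation in \eqref{eq:convex} is at least
\[
\Delta(r)\Big(\tfrac12be^{-2\beta}\,\E_\Q[\pi'(R)]-2e^\beta\sinh t\Big)\ge\tfrac14\,bm\,e^{-2\beta}\,\Delta(r).
\]
For large $N$ we have $M\Delta(r)\ge\frac12\alpha c_\kappa\sqrt{kN}$, so \eqref{eq:convex} implies \eqref{eq:positive}.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
There are $t,c_2,\delta>0$ such that $A_k(t)\le e^{-c_2\sqrt{kN}}$ for large $N$ and $1\le k\le\delta N$. For $\beta<\infty$ this is Proposition~\ref{prop:positive}. For $\beta=\infty$ it follows from Proposition~\ref{prop:zero} with $t=1$ and Lemma~\ref{lem:split}; the prefactor $e\sqrt M$ is absorbed because $\sqrt{kN}\ge\sqrt N$.

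Put $a\coloneqq c_2/(2t)$, and decrease $\delta$ so that $\gamma(r)\le c_2\sqrt r/4$ on $(0,\delta]$. A union bound over the sphere around each center gives
\[
\E[\pi(\cD_k(a))]\le\sum_{\bsig}\sum_{\btau\in S_k(\bsig)}\E\Big[\pi(\bsig)\,e^{-t(H(\btau)-H(\bsig)-a\sqrt{kN})}\Big]
=\binom Nk e^{ta\sqrt{kN}}A_k(t)\le e^{-c_2\sqrt{kN}/4}. \qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:frozen}]
Take $a,c,\delta$ from Theorem~\ref{thm:main}. If $\beta<\infty$, decrease $\delta$ so that Lemma~\ref{lem:det} applies. The set $\cD\coloneqq\bigcup_{1\le k\le\delta N}\cD_k(a)$ satisfies $\E[\pi(\cD)]\le Ne^{-c\sqrt N}$. By Markov's inequality, for large $N$ we have $\pi(\cD)\le e^{-c\sqrt N/3}$ with probability at least $1-e^{-c\sqrt N/3}$.

Let $\bsig\notin\cD$. If $\beta=\infty$, every $\btau\ne\bsig$ in $B_{\delta N}(\bsig)$ has $H(\btau)>0$ and is not a solution. If $\beta<\infty$, Lemma~\ref{lem:det} gives
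\[
\pi\big(B_{\delta N}(\bsig)\setminus\{\bsig\}\big)\le Ne^{-\beta a\sqrt N/2}\pi(\bsig).
\]
In both cases \eqref{eq:frozen} follows after decreasing $c$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dyn}]
Take $a,c,\delta$ from Theorem~\ref{thm:main}. Decrease $\delta$ so that $2\delta<\eps$ and $\gamma(r)\le\beta a\sqrt r/4$ on $(0,\delta]$. Then Lemma~\ref{lem:det} applies with both $a$ and $a/2$.

The stationary chain reaches distance $k$ from its starting point within $T$ steps with probability at most
\[
\E[\pi(\cD_k(a))]+Te^{-\beta a\sqrt{kN}/2}.
\]
This proves the second claim, with a smaller constant $c$.

For the first claim, let $k=\lfloor\delta N\rfloor$ and consider the depth of the best pair of disjoint wells,
\[
\Gamma\coloneqq\max_{d(\bsig^1,\bsig^2)>2k}\ \min_{i=1,2}\ \min_{\btau\in S_k(\bsig^i)}\big[H(\btau)-H(\bsig^i)\big].
\]
Lemma~\ref{lem:remote} with $\lambda=0$, together with $\pi'\le e^\beta\pi$, gives
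\[
\E\big[\pi^{\otimes2}\big(d(\bsig^1,\bsig^2)\ge\eps N\big)\big]\ge me^{-\beta}.
\]
By \eqref{eq:main}, both replicas avoid $\cD_k(a)$ except with exponentially small probability. Hence, for large $N$,
\begin{equation}\label{eq:posprob}
\PP\big(\Gamma\ge a\sqrt{kN}\big)\ge\tfrac12me^{-\beta}.
\end{equation}
Replacing one pattern changes $\Gamma$ by at most $2$. By \eqref{eq:McD}, $|\Gamma-\E\Gamma|<\frac14a\sqrt{kN}$ outside an event whose probability is exponentially small in $N$. In view of \eqref{eq:posprob}, this forces $\E\Gamma\ge\frac34a\sqrt{kN}$. Outside that event we therefore have $\Gamma\ge\frac12a\sqrt{kN}$. The third part of Lemma~\ref{lem:det}, applied with $a/2$, then gives $4\,\tmix\ge e^{\beta a\sqrt{kN}/4}$, which is exponentially large in $N$.
\end{proof}

\noindent\textbf{On the size and shape of the wells:}
At zero temperature the radius is explicit. Letting $t\to\infty$ in \eqref{eq:zero} shows that the expected fraction of solutions with another solution at distance $k$ is at most
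\[
e\sqrt M\binom Nk e^{-M\Delta(k/N)} .
\]
So for $\beta=\infty$, Corollary~\ref{cor:frozen} holds with any $\delta<\frac12$ such that $\gamma(r)<\alpha\Delta(r)$ on $(0,\delta]$. We do not expect this radius to be optimal.

For $\beta<\infty$, the depth $\sqrt{kN}$ in Theorem~\ref{thm:main} is of the right order. Indeed, \eqref{eq:f} with $\lambda=0$ and $f/\bar f\le e^{2\beta}$ gives
\[
2^N\E\big[\pi(\bsig)\,|H(\btau)-H(\bsig)|\big]\le2e^{2\beta}M\Delta(k/N)\le\alpha e^{2\beta}\sqrt{kN}.
\]

\medskip\noindent\textbf{On binary patterns:}
The case $\beta=\infty$ of Theorem~\ref{thm:main} and Corollary~\ref{cor:frozen} also holds for patterns that are uniform on $\{-1,1\}^N$. Proposition~\ref{prop:zero} and its proof are unchanged once $\Delta(k/N)$ is replaced by $\PP_g(D_+)$. It remains to check that $\PP_g(D_+)\ge c\sqrt{k/N}$ for $1\le k\le N/2$.

Write $\langle g,\bsig\rangle=X+Y$ and $\langle g,\btau\rangle=X-Y$, where $X$ and $Y$ are independent sums of $N-k$ and $k$ random signs. Then
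\[
D_+=\{\kappa\sqrt N-Y\le X<\kappa\sqrt N+Y\}.
\]
By symmetry and the Paley--Zygmund and Chebyshev inequalities, $\sqrt k/2\le Y\le4\sqrt k$ with probability at least $1/16$. For such $Y$, the interval above contains $Y$ points of the lattice $N-k+2\mathbb Z$. By the local central limit theorem, $X$ takes each of these values with probability at least $c'/\sqrt N$, where $c'>0$ depends only on $\kappa$. This gives the required bound.

\end{document}
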